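# Stability conditions on hereditary categories: classification and contractibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of Bridgeland stability conditions is contractible for every finite-dimensional hereditary algebra, for the nilpotent representations of every finite quiver, and for every weighted projective curve. For hereditary algebras, including wild ones, we classify all stability conditions. The proofs rest on a canonical semiorthogonal decomposition attached to each stability condition, whose pieces can be deformed independently.

## 1. Introduction

Stanley and van Roosmalen [SvR] showed that a t-structure on the derived category of a hereditary algebra amounts to a chain of wide subcategories, with an independent choice of tilting torsion class in each layer. The continuous counterpart of a bounded t-structure is a stability condition [Br]. The basic problems are to describe all stability conditions and to decide whether the manifold they form is contractible.

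We consider two classes of hereditary abelian categories $\mathcal A$, each with a lattice $\Lambda$ of rank $n\ge1$.

* **(L)** $\mathcal A$ is a hereditary length category with finitely many simple objects, and $\Lambda=K_0(\mathcal A)$. Examples are modules over a hereditary Artin algebra and nilpotent representations of a finite quiver.
* **(C)** $\mathcal A=\operatorname{coh}\mathbb X$ for a weighted projective curve $\mathbb X$ of any genus over an algebraically closed field, and $\Lambda$ is the numerical Grothendieck group.

Put $\mathcal D=D^b(\mathcal A)$. We write $\operatorname{Stab}(\mathcal D)$ for the space of all stability conditions $\sigma=(Z,\mathcal P)$ with the support property for $\Lambda$.

**Theorem A.** *In cases (L) and (C), the whole space $\operatorname{Stab}(\mathcal D)$ is contractible. It is diffeomorphic to $\mathbb R^{2n}$.*

By [vR], these cases include, up to derived equivalence, every indecomposable numerically finite hereditary category with Serre duality over an algebraically closed field.

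The main tool is a structure theorem. It needs only the condition (F) of §2, which holds in case (C) and whenever $\Lambda=K_0(\mathcal A)/\text{torsion}$.

**Theorem B.** *Let $\mathcal A$ be any hereditary abelian category with a lattice satisfying (F), and let $\sigma\in\operatorname{Stab}(\mathcal D)$. The subcategory*
$$\mathcal W_\sigma(\phi)=\operatorname{thick}\big(\mathcal A\cap\mathcal P(>\phi)\big)$$
*is locally constant away from finitely many critical phases $\phi_1>\dots>\phi_r$. Its values away from these phases form a flag $0=\mathcal W_0\subsetneq\dots\subsetneq\mathcal W_r=\mathcal D$ of right admissible subcategories, and $\sigma$ restricts to each $\mathcal W_i\cap\mathcal W_{i-1}^\perp$. These $r$ restrictions can be moved independently by $\widetilde{GL}_2^+(\mathbb R)$, as long as the critical phases keep their order.*

Call a wide subcategory of a module category *exceptional* if it is generated by an exceptional sequence.

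**Theorem C.** *Let $R$ be a finite-dimensional hereditary algebra over a field, with $n$ simple modules. Stability conditions on $D^b(\operatorname{mod}R)$ correspond bijectively to the following data:*

1. *a chain $0=W_0\subsetneq\dots\subsetneq W_r=\operatorname{mod}R$ of exceptional subcategories;*
2. *a basic tilting object $T_i$ in each layer $W_i\cap{}^\perp W_{i-1}$, up to isomorphism;*
3. *real numbers $\phi_1>\dots>\phi_r$;*
4. *a positive mass for each of the $n$ simple modules of $\prod_i\operatorname{End}(T_i)$.*

*This partitions the stability manifold into cells of dimension $n+r$. The open cells are indexed by the complete exceptional sequences of modules. Every stability condition admits a full exceptional collection of stable objects.*

In §8 we deduce that the noncrossing partition posets of all symmetrizable Kac–Moody Weyl groups are homotopy Cohen–Macaulay.

### Previous results

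Contractibility was known for:

* Dynkin quivers [QW], and more generally silting-discrete algebras [PSZ, AMY], which in the hereditary case are the representation-finite ones;
* acyclic quivers with two vertices [Ok, Ma, DK2];
* affine type $A$ [DK1, HKK, QZ];
* unweighted curves [Br, Ma, Ok].

Affine types $D$ and $E$ are left open in [QZ]. To my knowledge Theorem A is new for these, for connected wild quivers with at least three vertices, and for tubular and wild weighted projective lines. In higher dimension the stability manifold can be disconnected [No].

Connectedness for connected acyclic quivers is stated in [OW]. It is deduced there from the assertion that every stability condition has a rotated heart of finite length with finitely many simples. Example 7.3 shows that this assertion fails for a wild quiver with four vertices. Theorem A proves connectedness independently.

Filtering an aisle by wide closures is the idea of [SvR]. Gluing stability conditions goes back to [CP]; see also [EH]. Contracting a stability space by shrinking a range of phases is the strategy of [BB]. What is new here is that every stability condition has a canonical glued form, and that this form gives a globally defined shrinking map.

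## 2. Preliminaries

Throughout, $\mathcal A$ is a nonzero, essentially small abelian category with $\operatorname{Ext}^2=0$. Every object of $\mathcal D$ is a finite direct sum of shifts of objects of $\mathcal A$, and
$$\operatorname{Hom}(\mathcal A[i],\mathcal A[j])=0\quad\text{unless } j\in\{i,i+1\}.\tag{1}$$
Let $\mathcal A[\le k]$ consist of the sums of objects of $\mathcal A[j]$ with $j\le k$, and define $\mathcal A[\ge k]$ similarly. Both are closed under extensions. We write $E=E_{\rm lo}\oplus E_{\rm hi}$ with $E_{\rm lo}\in\mathcal A[\le0]$ and $E_{\rm hi}\in\mathcal A[\ge1]$.

Let $E\to M$ be the coreflection of $M\in\mathcal A$ into an aisle or a right admissible subcategory. By the universal property, every nonzero summand of $E$ maps nontrivially to $M$. Hence
$$E=M_0\oplus M_1[-1]\quad\text{with }M_0,M_1\in\mathcal A.\tag{2}$$

### Stability conditions

Fix a surjection $v:K_0(\mathcal D)\to\Lambda$ onto a lattice of finite rank, and a Euclidean norm on $\Lambda_\mathbb R$. Write $\|E\|=\|v(E)\|$. A *support constant* for $\sigma$ is a number $C$ with $\|E\|\le C|Z(E)|$ for all semistable $E$.

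Let $m=m_\sigma$ denote the mass. The support property implies that $\|E\|\le Cm(E)$ for all $E$, that masses of nonzero objects have a positive lower bound, and that each $\mathcal P(\phi)$ has finite length. Only countably many $\mathcal P(\phi)$ are nonzero.

The topology is given by Bridgeland's generalized metric, which controls $\phi^\pm(E)$ and $\log m(E)$ uniformly in $E$. The map $\sigma\mapsto Z$ is a local homeomorphism [Br]. More precisely, the open ball of radius $1/C$ about $Z$ lifts to a neighbourhood of $\sigma$. This is [Ba, Theorem 1.2], applied to the quadratic form $C^2|Z|^2-\|\cdot\|^2$.

**Lemma 2.1.** *(a) A path of central charges $Z^t$, $t\in[0,1]$, lifts from a given initial stability condition if every partial lift over an interval $[0,T)$ has a support constant independent of $t$.*

*(b) If a continuous family of paths lifts from a continuous family of initial points, then the lifts form a continuous family.*

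*Proof.* Part (a) follows from the lower bound on the radius. Part (b), like uniqueness of lifts, holds for any local homeomorphism of Hausdorff spaces: cover one lifted path by finitely many charts. ∎

We write elements of $\widetilde{GL}_2^+(\mathbb R)$ as pairs $g=(G,\gamma)$, where $G$ is a real-linear map of $\mathbb C$ and $\gamma:\mathbb R\to\mathbb R$ lifts its action on phases. They act by $g\sigma=(GZ,\mathcal P\circ\gamma^{-1})$.

Put $\mathcal H_\phi=\mathcal P(\phi,\phi+1]$ and $\theta_\phi=\operatorname{Im}(e^{-i\pi\phi}Z)$. Let $\mu_\phi(E)$ be the sum of $\theta_\phi$ over the $\mathcal H_\phi$-cohomology objects of $E$. Equivalently, it is the sum of $|\theta_\phi|$ over the Harder–Narasimhan (HN) factors of $E$. It is additive on direct sums and subadditive on triangles. Since $|\sin x|+|\sin y|\ge|\sin(x-y)|$, we have
$$\sin(\pi d)\,m\le\mu_\phi+\mu_{\phi+d}\le2m\qquad(0<d\le\tfrac12).\tag{3}$$

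In §§4–5 we assume:

> **(F)** For every $\sigma\in\operatorname{Stab}(\mathcal D)$, every homomorphism $h:K_0(\mathcal D)\to\mathbb R$ with $|h(E)|\le\text{const}\cdot m_\sigma(E)$ for all $E$ factors through $\Lambda$.

This is trivial in case (L).

### Weighted curves

Let $\nu:\mathbb X\to X_0$ be the map to the underlying smooth curve. Let $\delta\in\Lambda$ be the class of an ordinary point, and normalize $\deg\delta=1$. We use the following standard facts.

* An indecomposable sheaf has finite length or is a vector bundle, and vector bundles are filtered by line bundles.
* Simple sheaves have finitely many classes, all of positive degree.
* Classes of line bundles lie in finitely many cosets of $\mathbb Z\delta$.
* The kernel of $v$ is $\nu^*\operatorname{Pic}^0(X_0)$.

The first three give a constant $B$ with
$$\|M\|\le B\deg M\ \ (M\text{ of finite length}),\qquad \|v(M)-\deg(M)\delta\|\le B\operatorname{rk}M\ \ (M\text{ a bundle}).\tag{4}$$
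In particular slope stability has the support property, so $\operatorname{Stab}(\mathcal D)\neq\emptyset$ in case (C). In case (L) one can take $Z=i\cdot\text{length}$.

**Lemma 2.2.** *Condition (F) holds in case (C).*

*Proof.* Choose a nonconstant map $X_0\to\mathbb P^1$, and let $L$ be the pullback of $\mathcal O(1)$. For every $x\in X_0$, some $\mathcal O_{jx}$ with $j\ge1$ is a summand of the cone of a map $\mathcal O\to L$. By (3), the masses of the sheaves $\nu^*\mathcal O_{jx}$ so obtained are bounded. Hence $h(\nu^*\mathcal O_x)$ is bounded independently of $x$.

By Riemann–Roch, every element of $\operatorname{Pic}^0(X_0)$ is a sum of boundedly many classes $[\mathcal O_x]-[\mathcal O_y]$. So $h$ is bounded on the group $\ker v$, and therefore vanishes on it. ∎

## 3. A lemma on t-structures

Let $\mathcal V$ be the aisle of a bounded t-structure on $\mathcal D$, so that $\mathcal V[1]\subset\mathcal V$. Let $\mathcal H$ be its heart and $H^j$ its cohomology functors. Put
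$$\mathcal N=\mathcal V\cap\mathcal A[\le0],\qquad\mathcal W=\operatorname{thick}(\mathcal V\cap\mathcal A)=\operatorname{thick}(\mathcal N),\qquad\mathcal S=\mathcal H\cap\mathcal W.$$
Part (c) of the next lemma is a form of [SvR, Proposition 3.4].

**Lemma 3.1.**

*(a) $\mathcal S$ is a Serre subcategory of $\mathcal H$, and $\mathcal W$ consists of the objects whose $\mathcal H$-cohomology lies in $\mathcal S$.*

*(b) If $X\to X''$ is an epimorphism in $\mathcal H$ and $X''\in\mathcal S$, then some subobject of $X$ lying in $\mathcal S$ maps onto $X''$.*

*(c) Every $M\in\mathcal A\cap\mathcal W$ fits in a triangle $M\to F\to E\to M[1]$ with $E,F\in\mathcal N$. In particular $M[1]\in\mathcal V$.*

*(d) An object of $\mathcal H$ lies in $\mathcal W^\perp$ if it has no nonzero subobject in $\mathcal S$, or if it lies in $\mathcal A[\ge2]$.*

*Proof.* Call a morphism in $\mathcal V$ a *cover* if its fibre lies in $\mathcal V$, that is, if it is an epimorphism on $H^0$. Let $\mathcal S'$ consist of the $X\in\mathcal H$ that admit a cover $E\to X$ with $E\in\mathcal N$. We make two observations.

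(i) For such a cover, $E$ maps nontrivially to every nonzero summand of $X$. So $X\in\mathcal A[\le1]$ by (1), and the fibre lies in $\mathcal N$. In particular $\mathcal S'\subset\mathcal W$.

(ii) Let $X\to X''$ be any cover, with fibre $X'$, and let $E\to X''$ be a morphism with $E\in\mathcal N$. By (1), the composite $E\to X'[1]$ factors through $X'_{\rm lo}[1]$. Let $\tilde E$ be the fibre of $E\to X'_{\rm lo}[1]$. Since $X'_{\rm lo}\in\mathcal N$, we have $\tilde E\in\mathcal N$ and $\tilde E\to E$ is a cover. By construction, $\tilde E\to X''$ lifts to $X$.

The class $\mathcal S'$ is closed under quotients, and by (ii) under extensions. Suppose $X'\subset X$ and $E\to X$ is a cover with $E\in\mathcal N$. The fibre $F$ of $E\to X/X'$ lies in $\mathcal N$ by (i). The octahedral axiom gives a map $F\to X'$ with the same fibre as $E\to X$, so $X'\in\mathcal S'$. Thus $\mathcal S'$ is a Serre subcategory.

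The objects with cohomology in $\mathcal S'$ therefore form a thick subcategory of $\mathcal W$. It contains $\mathcal N$. Indeed, for $E\in\mathcal N$ the map $E\to H^0E$ is a cover, and its fibre $T\in\mathcal V[1]$ satisfies $T[-1]\in\mathcal N$ by (i), so we can iterate. Hence this thick subcategory is $\mathcal W$, and $\mathcal S'=\mathcal S$. This proves (a). Part (b) follows from (ii) by taking the image of $H^0\tilde E\to X$.

For (c), assume $M\ne0$ and let $j$ be maximal with $H^jM\ne0$. There is a nonzero map $M\to H^j(M)[-j]$, and $H^jM\in\mathcal S\subset\mathcal A[\le1]$. Hence $j\le1$, that is, $M[1]\in\mathcal V$. Apply (ii) to the cover $M[1]\to H^0(M[1])$ to obtain a cover $E\to M[1]$ with $E\in\mathcal N$. Its fibre is an extension of $E$ by $M$, so it lies in $\mathcal N$.

For (d), in either case $X_{\rm lo}=0$, because $X_{\rm lo}\in\mathcal H\cap\mathcal N\subset\mathcal S$. Let $M\in\mathcal V\cap\mathcal A$. Then $\operatorname{Hom}(M,X[j])$ vanishes for $j<0$ by the t-structure axioms, and for $j>0$ by (1). For $j=0$ it vanishes in the first case because $H^0M\in\mathcal S$, and in the second case by (1). ∎

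## 4. The canonical flag

Fix $\sigma$ and apply §3 to the aisles $\mathcal P(>\phi)$. This gives categories $\mathcal N(\phi)$, $\mathcal W(\phi)$ and $\mathcal S(\phi)$, and $\mathcal W(\phi)$ decreases as $\phi$ increases. By (2), the truncation $M_{>\phi}$ of any $M\in\mathcal A$ lies in $\mathcal N(\phi)$. Together with Lemma 3.1(c), this gives
$$\mathcal W(\phi)=0\ \Rightarrow\ \mathcal A\subset\mathcal P(\le\phi),\qquad \mathcal W(\phi)=\mathcal D\ \Rightarrow\ \mathcal A\subset\mathcal P(>\phi-1).\tag{5}$$

**Proposition 4.1.** *The function $\mathcal W(\phi)$ is locally constant away from a finite set. It equals $0$ for $\phi\gg0$ and $\mathcal D$ for $\phi\ll0$.*

*Proof.* Let $\Lambda(\phi)\subset\Lambda_\mathbb R$ be the span of the classes of $\mathcal W(\phi)$. This is monotone, hence locally constant away from a finite set. We show that $\mathcal W$ is constant on any open interval $J$ on which $\Lambda(\phi)$ is constant.

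Take $a<b$ in $J$ with $b-a<1$. Choose $c\in J$ with $b<c<a+1$ and $\mathcal P(c)=0$. We work in the heart $\mathcal H_{c-1}=\mathcal P(c-1,c]$, with $\theta=\theta_{c-1}$. For $X$ in this heart put
$$f(X)=\sup\{\theta(Y): Y\subset X,\ Y\in\mathcal W(c)\}.$$
On short exact sequences, $f$ is subadditive by Lemma 3.1(a) and superadditive by Lemma 3.1(b). So $h=\theta-f$ extends to a homomorphism $K_0(\mathcal D)\to\mathbb R$. It vanishes on $\mathcal W(c)$ and satisfies $|h|\le m$. By (F) it factors through $\Lambda$. Since $\Lambda(a)=\Lambda(c)$, it vanishes on $\mathcal W(a)$.

Let $M\in\mathcal A\cap\mathcal P(>a)$. We must show that $M\in\mathcal W(b)$. Since $M_{>c}\in\mathcal W(c)$, it suffices to treat $X=M_{\le c}$, which lies in $\mathcal P(a,c]\cap\mathcal W(a)$.

There is $\eta>0$ such that $\theta\ge\eta$ on nonzero semistable objects with phase in $[a,b]$. As $h(X)=0$, we can choose $Y\subset X$ in $\mathcal W(c)$ such that $Q=X/Y$ has $\theta(Q)<\eta$. Then $Q\in\mathcal P(b,c]\cap\mathcal W(a)$, so $Q_{\rm lo}\in\mathcal N(b)$.

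By Lemma 3.1(d), $Q_{\rm hi}[1]\in\mathcal W(c)^\perp$. Hence $f(Q_{\rm hi})=0$ and $\theta(Q_{\rm hi})=h(Q_{\rm hi})=0$. This forces $Q_{\rm hi}\in\mathcal P(c)=0$. So $Q$, $X$ and $M$ lie in $\mathcal W(b)$.

Finally, $\bigcup_\phi\mathcal W(\phi)=\mathcal D$ by definition, and $\bigcap_\phi\mathcal W(\phi)=0$ by Lemma 3.1(c). ∎

Call $\phi$ *regular* if $\mathcal W$ is constant near $\phi$, and *critical* otherwise. Let $\operatorname{Crit}(\sigma)$ be the finite nonempty set of critical phases. The values of $\mathcal W$ at regular phases form the *canonical flag* of $\sigma$.

If $\sigma$ and $\tau$ are at distance less than $\varepsilon$, then
$$\mathcal W_\sigma(\phi+\varepsilon)\subset\mathcal W_\tau(\phi)\subset\mathcal W_\sigma(\phi-\varepsilon).\tag{6}$$
In particular $\min\operatorname{Crit}$ and $\max\operatorname{Crit}$ are continuous functions.

**Proposition 4.2.** *Suppose $\mathcal W(\phi)=\mathcal W$ for all $\phi$ in an open interval $J$. Then every $E\in\mathcal D$ fits in a triangle $E'\to E\to E''$ with $E'\in\mathcal W$ and $E''\in\mathcal W^\perp$. For $\phi\in J$, both projection functors preserve $\mathcal H_\phi$.*

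*Proof.* The objects admitting such a triangle form a triangulated subcategory, so it suffices to treat semistable objects. Any semistable object has a shift in
$$\mathcal C=\mathcal P(b,a+1]=\mathcal H_a\cap\mathcal H_b$$
for suitable $a<b$ in $J$ with $b-a<1$.

Suppose $X\in\mathcal C$ is not in $\mathcal W^\perp$. By Lemma 3.1(d), it has a nonzero subobject $Y\in\mathcal W$ in $\mathcal H_b$. Let $U\subset X/Y$ be the HN part with phases $>a+1$, and let $\tilde Y\subset X$ be its preimage. Then $Y$, $\tilde Y$ and $X/\tilde Y$ lie in $\mathcal C$. The triangle $U[-1]\to Y\to\tilde Y$ is a short exact sequence in $\mathcal H_a$. Since $\mathcal S(a)$ is a Serre subcategory, $\tilde Y\in\mathcal W$.

Now replace $X$ by $X/\tilde Y$. The process terminates, because $\theta_{(a+b)/2}$ has a positive lower bound on the nonzero objects of $\mathcal C$. This gives the triangles.

Next let $\phi\in J$ and $X\in\mathcal H_\phi$. Let $Y\in\mathcal S(\phi)$ be the image of $H^0(X')\to X$. Every subobject of $X$ in $\mathcal S(\phi)$ factors through $X'$, so it is contained in $Y$. Hence $X/Y\in\mathcal W^\perp$ by Lemma 3.1(a),(d). By uniqueness of the triangle, $X'=Y$ and $X''=X/Y$. ∎

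Thus $\mathcal W$ and $\mathcal W^\perp$ are kernels of t-exact functors. They meet $\mathcal H_\phi$ in Serre subcategories, and they are closed under taking HN factors and stable factors. Moreover
$$\mu_\phi(E)=\mu_\phi(E')+\mu_\phi(E'')\qquad(\phi\in J).\tag{7}$$

### Subflags

For a flag $\mathcal W_\bullet=(0=\mathcal W_0\subsetneq\dots\subsetneq\mathcal W_r=\mathcal D)$ of right admissible subcategories, put $\mathcal D_i=\mathcal W_i\cap\mathcal W_{i-1}^\perp$. Let $p_i:\mathcal D\to\mathcal D_i$ be the projection to $\mathcal W_i$ followed by the projection to $\mathcal W_{i-1}^\perp$.

Let $U(\mathcal W_\bullet)$ be the set of $\sigma$ whose canonical flag contains every $\mathcal W_i$. It is open by (6). For $\sigma\in U(\mathcal W_\bullet)$, choose regular phases $a_0>\dots>a_r$ with $\mathcal W_\sigma(a_i)=\mathcal W_i$, and put
$$\operatorname{Crit}_i(\sigma)=\operatorname{Crit}(\sigma)\cap(a_i,a_{i-1}).$$
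Suppose consecutive sets $\operatorname{Crit}_i(\sigma)$ are more than $d$ apart, where $0<d\le\frac12$. Applying (3) and (7) twice gives
$$m(p_iE)\le(2/\sin\pi d)^2\,m(E).$$
By (F), the $p_i$ therefore descend to $\Lambda$, and $\Lambda=\bigoplus\Lambda_i$ with $\Lambda_i=v(K_0\mathcal D_i)$. The stability condition $\sigma$ restricts to a stability condition $\sigma_i$ on $(\mathcal D_i,\Lambda_i)$, which depends continuously on $\sigma$. Since $\|E\|\le\sum\|p_iE\|$, we obtain:
$$\text{if all }\sigma_i\text{ have support constant }C,\text{ then }\sigma\text{ has support constant }rC(2/\sin\pi d)^2.\tag{8}$$

We next show that $\sigma_i$ determines $\operatorname{Crit}_i(\sigma)$. For a stability condition $\tau$ on $\mathcal D_i$, put
$$\mathcal W^i_\tau(\phi)=\operatorname{thick}\Big(\mathcal W_{i-1}\cup\big(p_i(\mathcal A\cap\mathcal W_i)\cap\mathcal P_\tau(>\phi)\big)\Big).$$
This decreases in $\phi$ and lies between $\mathcal W_{i-1}$ and $\mathcal W_i$.

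**Lemma 4.3.** *For $\sigma\in U(\mathcal W_\bullet)$ and $a_i\le\phi\le a_{i-1}$, we have $\mathcal W_\sigma(\phi)=\mathcal W^i_{\sigma_i}(\phi)$. Hence $\operatorname{Crit}_i(\sigma)$ is the set of jumps of $\mathcal W^i_{\sigma_i}$.*

*Proof.* Put $b=a_{i-1}$ and let $M\in\mathcal A\cap\mathcal W_i$. By (2) there is a triangle
$$M'\to M\to p_iM,\qquad M'=M_0\oplus M_1[-1],\qquad M_0,M_1\in\mathcal A\cap\mathcal W(b).$$
By Lemma 3.1(c), choose triangles $M_j\to F_j\to E_j$ with $E_j,F_j\in\mathcal N(b)$.

The composite $E_1[-2]\to M_1[-1]\to M$ vanishes by (1). By the universal property of $M'\to M$, its first arrow vanishes. So $M_1$ is a summand of $F_1$, and therefore $M'[1]\in\mathcal P(>b)$. Consequently $M\in\mathcal P(>\phi)$ implies $p_iM\in\mathcal P(>\phi)$. This gives $\mathcal W_\sigma(\phi)\subset\mathcal W^i_{\sigma_i}(\phi)$.

Conversely, suppose $p_iM\in\mathcal P(>\phi)$. Form the homotopy pushout $\tilde M$ of $M$ along $M'\to M_0\to F_0$. There are triangles
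$$F_0\to\tilde M\to p_iM,\qquad M\to\tilde M\to E_0\oplus M_1.$$
The first gives $\tilde M\in\mathcal P(>\phi)$, and the second gives $\tilde M\in\mathcal A[\le0]$. So $\tilde M\in\mathcal N(\phi)$, and $p_iM\in\mathcal W_\sigma(\phi)$. ∎

## 5. Moving the pieces

For finite sets $S,S'\subset\mathbb R$, write $S>S'$ if $\min S>\max S'$.

**Proposition 5.1.** *Let $\sigma\in U(\mathcal W_\bullet)$. Let $g_i^t=(G_i^t,\gamma_i^t)$, $t\in[0,1]$, be paths in $\widetilde{GL}_2^+(\mathbb R)$ starting at the identity, with*
$$\gamma_1^t(\operatorname{Crit}_1\sigma)>\dots>\gamma_r^t(\operatorname{Crit}_r\sigma)\quad\text{for all }t.$$
*Then the path $Z^t=\sum_iG_i^tZp_i$ lifts to a path $\sigma^t$ in $U(\mathcal W_\bullet)$ starting at $\sigma$. It satisfies $(\sigma^t)_i=g_i^t\sigma_i$ and $\operatorname{Crit}_i(\sigma^t)=\gamma_i^t(\operatorname{Crit}_i\sigma)$.*

*Proof.* Consider a partial lift $\sigma^t$. While it stays in $U(\mathcal W_\bullet)$, the paths $(\sigma^t)_i$ and $g_i^t\sigma_i$ lift the same path of central charges, so they agree. Lemma 4.3 then gives the formula for $\operatorname{Crit}_i(\sigma^t)$.

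Suppose the lift first leaves $U(\mathcal W_\bullet)$ at time $s$. Choose phases $a_i$ strictly separating the sets $\gamma_i^s(\operatorname{Crit}_i\sigma)$. For $t<s$ close to $s$, the function $\mathcal W_{\sigma^t}$ equals $\mathcal W_i$ on a fixed neighbourhood of $a_i$. By (6), $\mathcal W_{\sigma^s}$ equals $\mathcal W_i$ near $a_i$. So $\sigma^s\in U(\mathcal W_\bullet)$, a contradiction.

By compactness of $[0,1]$, the gaps between the sets $\gamma_i^t(\operatorname{Crit}_i\sigma)$ are bounded below, and the $g_i^t\sigma_i$ have a common support constant. The whole path lifts by (8) and Lemma 2.1. ∎

This completes the proof of Theorem B.

The canonical flag jumps as $\sigma$ varies. Nevertheless, the pieces can be moved in a way that is continuous across all the jumps.

**Proposition 5.2.** *There is a continuous map $\operatorname{Stab}(\mathcal D)\times(0,1]\to\operatorname{Stab}(\mathcal D)$, $(\sigma,t)\mapsto\Phi_t\sigma$, with $\Phi_1=\mathrm{id}$ and $\operatorname{Crit}(\Phi_t\sigma)=t\cdot\operatorname{Crit}(\sigma)$.*

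*Proof.* For $\phi\in\mathbb R$ and $t>0$, define $G_\phi^t\in GL_2^+(\mathbb R)$ by
$$G_\phi^t\big(e^{i\pi\phi}(x+iy)\big)=e^{i\pi t\phi}(x+ity)\qquad(x,y\in\mathbb R).$$
Lift $t\mapsto G^t_\phi$ to the universal cover, with the identity at $t=1$. The lift sends the phase $\phi$ to $t\phi$.

Let $\sigma$ have critical phases $\phi_1>\dots>\phi_r$. Apply Proposition 5.1 to its canonical flag and the paths $G^t_{\phi_j}$. This gives $\Phi_t\sigma$, with the required critical phases and central charge $Z^t=\sum_jG_{\phi_j}^tZp_j$. By Lemma 2.1(b), it remains to show that $Z^t$ is jointly continuous in $(\sigma,t)$.

Fix $z\in\mathbb C$ and write $e^{-i\pi\phi}z=x(\phi)+iy(\phi)$. Then $x'=\pi y$ and $y'=-\pi x$, so
$$\frac{d}{d\phi}G_\phi^t(z)=\pi(1-t^2)\,e^{i\pi t\phi}\operatorname{Im}(e^{-i\pi\phi}z).$$
Fix $E\in\mathcal D$ and an interval $(a,b)$ containing $\operatorname{Crit}(\sigma)$. Integrate from $a$ to $\phi_j$ with $z=Z(p_jE)$, and sum over $j$. This gives
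$$Z^t(E)=G_a^t\big(Z(E)\big)+\pi(1-t^2)\int_a^b\theta_\phi\big(E_{\mathcal W(\phi)}\big)\,e^{i\pi t\phi}\,d\phi,\tag{9}$$
where $E_{\mathcal W(\phi)}$ is the projection of $E$ to $\mathcal W(\phi)$ for regular $\phi$. By (7), the integrand has absolute value at most $m_\sigma(E)$.

Let $\sigma^{(k)}\to\sigma$. By (6), the same interval $(a,b)$ works for large $k$. If $\phi$ is regular for $\sigma$, then for large $k$ it is regular for $\sigma^{(k)}$ and $\mathcal W_{\sigma^{(k)}}(\phi)=\mathcal W_\sigma(\phi)$. So the integrands in (9) converge away from a finite set. They are uniformly bounded, because $m_{\sigma^{(k)}}(E)\to m_\sigma(E)$. Dominated convergence finishes the proof. ∎

## 6. Proof of Theorem A

Let $\Omega$ be the set of $\sigma$ with $\mathcal A\subset\mathcal P(-1,1)$.

**Lemma 6.1.** *(a) A point of $\Omega$ is determined by its central charge.*

*(b) Along a path of stability conditions with constant $\operatorname{Im}Z$, the categories $\mathcal P(>0)$ and $\mathcal P(<0)$ are constant. In particular, such a path stays in $\Omega$ if it starts there.*

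*Proof.* Let $\mathcal B$ be the heart of a bounded t-structure with $\mathcal B\subset\mathcal P(-1,1)$. Then $\mathcal P(>0)$ is the aisle obtained by tilting $\mathcal B$ at the torsion pair
$$\big(\mathcal B\cap\mathcal P(0,1),\ \mathcal B\cap\mathcal P(-1,0]\big).$$
The torsion class consists of the objects all of whose nonzero quotients have $\operatorname{Im}Z>0$. So $\mathcal B$ and $\operatorname{Im}Z$ determine $\mathcal P(>0)$, and dually $\mathcal P(<0)$.

For (a), take $\mathcal B=\mathcal A$. For (b), work near a given point of the path and take $\mathcal B=\mathcal P(-\frac12,\frac12]$ at that point. ∎

**Lemma 6.2.** *Assume (L) or (C). Let $\mathcal K\subset\Omega$ be compact, with $\mathcal W_\sigma(0)=\mathcal D$ for all $\sigma\in\mathcal K$. Let $\Theta$ be the convex hull of $\{\operatorname{Im}Z_\sigma:\sigma\in\mathcal K\}$. There are a real linear form $\rho_*$ on $\Lambda$ and constants $K\ge0$, $c>0$ such that*
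$$\rho_*(M)+K|\theta(M)|\ge c\|M\|\tag{10}$$
*for all $\theta\in\Theta$ and all indecomposable $M\in\mathcal A$.*

*Proof.* In case (L), take $\rho_*=\text{length}$ and $K=0$.

In case (C), let $\sigma\in\mathcal K$. The torsion class $\mathcal A\cap\mathcal P(>0)$ generates $\mathcal D$, so it contains a sheaf of positive rank. It therefore contains the skyscraper sheaf of an ordinary point, and $\operatorname{Im}Z_\sigma(\delta)>0$.

By compactness, $\theta(\delta)\ge\kappa>0$ on $\Theta$. By (4) there is $B'$ with $|\theta(M)|\ge\kappa|\deg M|-B'\operatorname{rk}M$ for all bundles $M$ and all $\theta\in\Theta$. Take
$$K=2/\kappa,\qquad\rho_*=\deg+(KB'+1)\operatorname{rk}.$$
The left side of (10) is then at least $|\deg M|+\operatorname{rk}M$ for every indecomposable $M$. Now apply (4). ∎

We show that every continuous map $S^k\to\operatorname{Stab}(\mathcal D)$, $k\ge0$, is homotopic to a constant map.

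**Step 1: shrink the critical phases.** The critical phases are bounded on the image of the map. Apply $\Phi_t$ with $t$ small, and then raise all phases by $\frac12$. After this homotopy, the image $\mathcal K$ consists of stability conditions with $\operatorname{Crit}\subset(\frac14,\frac34)$. By (5) they satisfy
$$\mathcal A\subset\mathcal P(-\tfrac34,\tfrac34],\qquad\mathcal W(0)=\mathcal D.$$
Choose $\rho_*,K,c$ as in Lemma 6.2.

**Step 2: make the real part constant.** For $\sigma\in\mathcal K$ write $Z=\rho+i\theta$, and consider
$$Z^s=\rho^s+i\theta,\qquad\rho^s=(1-s)\rho+s\rho_*.$$
We claim that this path lifts. (Compare the convexity results of [Li].)

Let $C$ be a support constant for $\sigma$. For $\varepsilon<\frac14$ we have $\mathcal P[-\varepsilon,\varepsilon]\subset\mathcal A$. A stable object $M$ in this range is indecomposable and satisfies
$$|\theta(M)|\le\sin(\pi\varepsilon)\,\|Z\|\,\|M\|,\qquad\rho(M)\ge\cos(\pi\varepsilon)\,\|M\|/C.$$
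Take $\varepsilon$ small and use (10). We get $c'>0$ such that $\rho^s(M)\ge c'\|M\|$ for all $s$ and all these stable objects. By additivity, the inequality holds on all of $\mathcal P[-\varepsilon,\varepsilon]$.

A partial lift $\sigma^s$ has heart $\mathcal P(0,1]$ by Lemma 6.1(b). Let $E$ in this heart be $\sigma^s$-semistable. Its HN filtration for $\sigma$ gives a subobject $E_+\in\mathcal P[1-\varepsilon,1]$, a middle part $E_0\in\mathcal P(\varepsilon,1-\varepsilon)$, and a quotient $E_-\in\mathcal P(0,\varepsilon]$.

If both $E_+$ and $E_-$ were nonzero, then $\rho^s(E_+)<0<\rho^s(E_-)$ would contradict semistability. So one of them vanishes; call the other $E_1$. Then
$$\|E_0\|\le\frac{C\,\theta(E)}{\sin\pi\varepsilon},\qquad c'\|E_1\|\le|\rho^s(E_1)|\le|\rho^s(E)|+\|\rho^s\|\,\|E_0\|.$$
This gives a support constant independent of $s$. By Lemma 2.1 the paths lift to a homotopy, which stays in $\Omega$ by Lemma 6.1(b).

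**Step 3: make the imaginary part constant.** Fix $\theta_*\in\Theta$, and continue along
$$Z^s=\rho_*+i\big((1-s)\theta+s\theta_*\big).$$
Stable objects are shifts of indecomposable objects of $\mathcal A$. So by (10), every partial lift has support constant $(1+K)/c$, and the paths lift to a homotopy $\sigma^s$.

We check that it stays in $\Omega$. Put
$$\alpha(s)=\sup_{0\ne M\in\mathcal A}\phi^+_{\sigma^s}(M).$$
This function is continuous, and $\alpha(0)\le1$. For each $M$, some stable object $S$ of phase $\phi^+(M)$ maps nontrivially to $M$, so $S$ or $S[1]$ lies in $\mathcal A$. Hence $\alpha(s)$ is also the supremum of the phases of the $\sigma^s$-stable objects of $\mathcal A$.

By (10), each such phase $\psi$ satisfies $\cos\pi\psi+K|\sin\pi\psi|\ge0$. So $\alpha(s)$ avoids a fixed neighbourhood of $1$, and therefore $\alpha(s)<1$ for all $s$. Dually, $\inf_M\phi^-_{\sigma^s}(M)>-1$.

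At $s=1$, all members of the family lie in $\Omega$ and have the same central charge. They coincide by Lemma 6.1(a).

**Conclusion.** The manifold $\operatorname{Stab}(\mathcal D)$ is nonempty, metrizable and weakly contractible, so it is contractible.

The standard action of $\mathbb C$ is free and proper, since for any $E\neq0$ the continuous map $\sigma\mapsto(\phi^+_\sigma(E),\log m_\sigma(E))$ intertwines it with the translation action on $\mathbb R^2$. So $\operatorname{Stab}(\mathcal D)$ is diffeomorphic to $\mathbb C\times N$, where $N$ is a contractible complex manifold of dimension $n-1$.

If $n\le2$, then $N$ is a point or, by uniformization, diffeomorphic to $\mathbb R^2$. If $n\ge3$, use Stallings' theorem [St]: a contractible manifold of dimension at least $5$ that is a product of two open manifolds of positive dimension is diffeomorphic to Euclidean space. ∎

## 7. Classification for hereditary algebras

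Let $\mathcal A=\operatorname{mod}R$ as in Theorem C. We use the standard perpendicular calculus; see [HK, Appendix A]. Here ${}^\perp W$ is defined by the vanishing of both $\operatorname{Hom}(-,W)$ and $\operatorname{Ext}^1(-,W)$.

* A thick subcategory of $\mathcal D$ is right admissible if and only if it is left admissible, if and only if it is $D^b(W)$ for an exceptional subcategory $W$.
* An exceptional subcategory is again the module category of a finite-dimensional hereditary algebra.
* For exceptional $W'\subset W$, the layer $W\cap{}^\perp W'$ is exceptional, of rank $\operatorname{rk}W-\operatorname{rk}W'$. Its exceptional subcategories correspond to those of $\mathcal A$ between $W'$ and $W$.

Fix a flag $\mathcal W_i=D^b(W_i)$ of such subcategories, with layers $\mathcal B_i=W_i\cap{}^\perp W_{i-1}$. The functor $p_i$ restricts to an equivalence $D^b(\mathcal B_i)\to\mathcal D_i$. We use it to identify stability conditions on the two categories.

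For $M\in W_i$, the coreflection of $M$ into ${}^\perp\mathcal W_{i-1}$ has the same image under $p_i$ as $M$, and it lies in $\mathcal B_i[\le0]$ by (2). It follows that $\mathcal W^i_\tau(\phi)$ is generated by $\mathcal W_{i-1}$ and the category $\mathcal W_\tau(\phi)$ formed in $D^b(\mathcal B_i)$. So Lemma 4.3 says that
$$\operatorname{Crit}_i(\sigma)=\operatorname{Crit}(\sigma_i),\tag{11}$$
where the right side is computed with respect to $\mathcal B_i$.

**Theorem 7.1.** *Restriction is a biholomorphism*
$$U(\mathcal W_\bullet)\longrightarrow\Big\{(\tau_i)\in\prod_i\operatorname{Stab}(D^b\mathcal B_i):\ \operatorname{Crit}(\tau_1)>\dots>\operatorname{Crit}(\tau_r)\Big\}.$$

*Proof.* The map is well defined by (11). It is continuous and compatible with central charges, so it is a local biholomorphism. We show that each fibre is a single point.

Raising the phases of $\tau_i$ by $\ell_i=(r-i)L$, for $L\ge0$, preserves the inequalities. By Proposition 5.1, applied in both directions, and uniqueness of lifts, this operation identifies the fibres. So we may perform it with $L$ as large as we like.

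Write $\tau_i=(Z_i,\mathcal P_i)$ for the result. Since $\mathcal A$ is a length category with finitely many simples, there is $\kappa$, independent of $L$, with
$$p_i(\mathcal A)\subset\mathcal P_i[\ell_i-\kappa,\ell_i+\kappa].\tag{12}$$
Take $L>2\kappa+2$.

A $\tau_i$-stable object has the form $M[k]$ with $M=p_iM\in\mathcal A$, so its phase is within $\kappa$ of $\ell_i+k$. For $i\ne j$, a nonzero map from $\mathcal P_i(\phi)$ to $\mathcal P_j(\psi)$ forces $i>j$ by semiorthogonality, and then $\psi-\phi\ge L-2\kappa$ by (1). Hence
$$\operatorname{Hom}(\mathcal P_i(\phi),\mathcal P_j(\psi))=0\qquad(i\neq j,\ \psi\le\phi+1).\tag{13}$$

Put $\mathcal P(\phi)=\bigoplus_i\mathcal P_i(\phi)$ and $Z=\sum_iZ_ip_i$. The Hom-vanishing axiom follows from (13). To construct an HN filtration of $E$, concatenate those of the $p_iE$. By (13), adjacent factors from different pieces whose phases are not strictly decreasing form a split extension, so the factors can be sorted. The support property is immediate. Thus $\sigma=(Z,\mathcal P)$ is a stability condition.

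An object lies in $\mathcal P(>\phi)$ exactly when all its projections do. By (12), $\mathcal A\cap\mathcal P(>\phi)=W_i$ for $\phi$ near $\ell_i-L/2$. So $\sigma$ lies in $U(\mathcal W_\bullet)$ and in the given fibre. Any other point of the fibre has central charge $Z$ and a slicing containing $\mathcal P$, so it equals $\sigma$. ∎

For a tilting module $T$, let
$$\mathcal H(T)=\{E:\operatorname{Hom}(T,E[k])=0\text{ for all }k\ne0\}\simeq\operatorname{mod}\operatorname{End}(T).$$

**Proposition 7.2.** *We have $\operatorname{Crit}(\sigma)=\{\phi\}$ if and only if $\mathcal P(\phi)=\mathcal H(T)$ for a tilting module $T$.*

*Proof.* We may take $\phi=0$. Suppose $\operatorname{Crit}(\sigma)=\{0\}$. By (5), $\mathcal A\subset\mathcal P(\le0)$. Let $I$ be injective. Since $\operatorname{Hom}(\mathcal A[\le0],I[1])=0$, Lemma 3.1(c) makes $I$ a summand of an object of $\mathcal N(-\varepsilon)$, for every $\varepsilon>0$. So $I\in\mathcal P(0)$.

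The injectives span $K_0$, so $Z$ is real. Hence $\mathcal P(0)$ is a heart of finite length. By [KY], every such heart has the form $\mathcal H(T)$ for a unique basic silting complex $T$. As $\mathcal H(T)$ contains the injectives, $T$ has cohomology only in degree $0$. So $T$ is a tilting module.

Conversely, if $\mathcal P(0)=\mathcal H(T)$, then $\mathcal A\subset\mathcal P[-1,0]$ and the injectives lie in $\mathcal P(0)$. So $\mathcal W(\phi)$ is $0$ for $\phi\ge0$ and $\mathcal D$ for $\phi<0$. ∎

*Proof of Theorem C.* The canonical flag of $\sigma$ is $\mathcal W_\bullet$ exactly when $\sigma\in U(\mathcal W_\bullet)$ and each $\sigma_i$ has a single critical phase $\phi_i$. Theorem 7.1 and Proposition 7.2 now give the bijection, since the masses of the simple objects of $\mathcal H(T_i)$ can be chosen freely.

When $r=n$, each layer is generated by one exceptional module, and these modules form a complete exceptional sequence. Every complete exceptional sequence arises from a unique such flag.

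Finally, the quiver of the tilted algebra $\operatorname{End}(T_i)$ has no oriented cycles [HR]. So its simple modules can be ordered into a full exceptional collection in $\mathcal D_i$. They are $\sigma$-stable because $\mathcal D_i$ is closed under stable factors. Concatenate these collections. ∎

**Example 7.3.** Let $Q$ be the quiver $1\Rrightarrow2\to3\Rrightarrow4$, where $\Rrightarrow$ denotes three arrows. Let $\mathcal W$ be generated by the representations supported on $\{3,4\}$. Both $\mathcal W$ and $\mathcal W^\perp$ are equivalent to the derived category of the $3$-Kronecker quiver.

That category has a stability condition whose phases are dense in an interval [DHKK, §3]. Using $\widetilde{GL}_2^+(\mathbb R)$, we may assume that the interval has length greater than $\frac12$. Put this stability condition on both pieces, and raise the phases on $\mathcal W$ by $N+\frac12$ for a large integer $N$.

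Theorem 7.1 gives a stability condition on $D^b(\operatorname{rep}Q)$ whose phases are dense in $\mathbb R$. No heart $\mathcal P(\phi,\phi+1]$ can then have finite length with finitely many simples, since such a heart leaves a gap in the phases just above $\phi$. This is a counterexample to [OW, Theorem 1.1].

## 8. An application to noncrossing partitions

Let $NC(R)$ be the poset of exceptional subcategories of $\operatorname{mod}R$. By [HK], it is the noncrossing partition poset of the associated Weyl group and Coxeter element. Every symmetrizable Kac–Moody Weyl group arises in this way. Shellability of noncrossing partition posets is known in finite type [ABW], affine type [PS] and rank three [DPS].

**Corollary 8.1.** *For $n\ge2$, the order complex of $NC(R)\setminus\{0,\operatorname{mod}R\}$ is homotopy equivalent to a wedge of $(n-2)$-spheres, one for each basic tilting module. The poset $NC(R)$ is homotopy Cohen–Macaulay.*

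*Proof.* Let $Y$ be the set of stability conditions with exactly one critical phase. Its complement is the union of the open sets $U(0\subset\mathcal W\subset\mathcal D)$, where $\mathcal W$ is admissible, proper and nonzero.

Finitely many of these sets meet exactly when the corresponding subcategories form a chain $\mathcal W_\bullet$, and their intersection is then $U(\mathcal W_\bullet)$. By Theorem 7.1, this intersection is homeomorphic to $\prod_i\operatorname{Stab}(D^b\mathcal B_i)$: translate the phases in each factor, using the continuity of $\min\operatorname{Crit}$ and $\max\operatorname{Crit}$. It is therefore contractible by Theorem A. By the nerve theorem, $\operatorname{Stab}(\mathcal D)\setminus Y$ is homotopy equivalent to the order complex.

By Proposition 7.2, $Y$ is locally defined by equality of the phases of the $n$ simple objects of a heart $\mathcal H(T)$. So $Y$ is a closed submanifold of codimension $n-1$, with one component $\mathbb R\times\mathbb R_{>0}^n$ for each $T$.

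Since $\operatorname{Stab}(\mathcal D)$ is contractible, general position shows that the complement of $Y$ is $(n-3)$-connected. The Thom isomorphism identifies its reduced homology in degree $n-2$ with $H_0(Y)$. The order complex has dimension $n-2$, which gives the first claim. The second follows because every interval of $NC(R)$ has the form $NC(R')$. ∎
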